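\documentclass[reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{fullpage,amssymb,mathrsfs,hyperref}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincor}{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Cx}{\C^\times}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\bV}{\mathbf{V}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\hG}{\widehat{G}}
\newcommand{\hT}{\widehat{T}}
\newcommand{\Wa}{\widetilde{W}}
\newcommand{\lt}{\mathfrak{t}}
\newcommand{\fp}{\mathfrak{p}}
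\newcommand{\fc}{\mathfrak{c}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\sK}{\mathsf{K}}
\newcommand{\sa}{\mathsf{a}}
\newcommand{\sect}{\mathsf{s}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\sX}{\mathscr{X}}
\newcommand{\bbS}{\mathbb{S}}
\newcommand{\NW}{\mathbb{W}}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\aff}{\mathrm{aff}}
\newcommand{\BM}{\mathrm{BM}}
\newcommand{\stab}{\mathrm{Stab}}
\newcommand{\AFl}{\cA^{\Fl}_{G,\bN,\bV}}
\newcommand{\HFl}{H^{\bT}_\bullet(\Fl_G)}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Attr}{Attr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}

\begin{document}
\title{Sharp Polynomiality and $R$-Matrix Formulas for Iwahori--Coulomb Branch Actions on Quantum Cohomology}
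\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Chan, Chan, Chow and Lam showed that the Iwahori--Coulomb branch, a subalgebra of the equivariant homology of the affine flag variety, acts with polynomial matrix coefficients on the quantum cohomology of a semiprojective variety $X$. They computed this action for $X=T^*(G/P)$. For each $X$ with a contracting flavor symmetry, we determine all homology classes that have this polynomiality property. They are described by exact orders of vanishing, which are read off from fixed loci in $X$.

We then compute the action for every conical symplectic resolution, with no assumption on the fixed points. After conjugation by the stable envelope, each shift operator is an ordered product of $R$-matrices of fixed loci of finite cyclic groups. Consequences are:
\begin{enumerate}
\item The action is Laurent polynomial in the Novikov variables.
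\item The trigonometric double affine Hecke algebra is the optimal algebra for $T^*(G/P)$, whereas no Iwahori--Coulomb branch is optimal for the Hilbert scheme of three or more points in the plane.
\item The action commutes with the Namikawa--Weyl group.
\end{enumerate}
\end{abstract}
\maketitle

\section{Introduction}
Let $G$ be a connected reductive group with maximal torus $T$ and extended affine Weyl group $\Wa$, and let $F$ be a torus. Put $\hG=G\times F$, $\hT=T\times F$, $\bT=\hT\times\Cx_\hbar$ and $\sP=H^\bullet_{\bT}(\mathrm{pt})$. Consider a smooth connected quasi-projective $\hG$-variety $X$, an equivariant proper morphism $f\colon X\to\bN$ to a representation, and a $B^-\times F$-stable subspace $\bV\subseteq\bN$. As in \cite[\S2.5]{CCCL}, we assume that a cocharacter $\delta$ of $F$ acts on $\bN$ with positive weights.

Every $w\in\Wa$ gives a shift operator $\bbS_w$ on the localized equivariant quantum cohomology of $X$ \cite{Se,OP,BMO,MO,Ir}. A homology class of the affine flag variety, expanded in fixed points as $\Gamma=\sum_w c_w[w]\in\HFl$, acts by $\sum_w c_w\bbS_w$. We call $\Gamma$ \emph{polynomial} if the Poincar\'e pairing satisfies
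\begin{equation}\label{eq:poly}
(\Gamma\cdot\gamma,\gamma')\in\sP[[q_G]]
\end{equation}
for all $\gamma,\gamma'\in H^\bullet_\bT(X)$ such that $\gamma$ vanishes on $X\setminus f^{-1}(\bV)$ and $\gamma'$ vanishes on $f^{-1}(\bV)\setminus f^{-1}(0)$. Chan, Chan, Chow and Lam proved this property for the elements of the Iwahori--Coulomb branch $\AFl\subseteq\HFl$ \cite[Theorem~A]{CCCL}. They used it to compute the action for $X=T^*(G/P)$ \cite[Theorem~B]{CCCL}. Our first result replaces their sufficient condition by a necessary and sufficient one.

For a character $\chi$ of $\hT$, let $\bN_\chi$ be the weight space and put $\bN^\chi=\bigoplus_{j\ge1}\bN_{j\chi}$. Let $\Xi$ be the set of primitive characters $\xi=\chi+n\hbar$ of $\bT$ with $\bN^\chi\ne0$. For such $\xi$ we have $\bN^\chi=\bN^{\ker\chi}$, where $\ker\chi\subseteq\hT$ may be disconnected. The quotient
\[
Y_\chi=\bigl[(X^{\ker\chi}\setminus f^{-1}(0))\big/(\hT/\ker\chi)\bigr]
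\]
is a smooth projective orbifold, possibly empty, which maps to the weighted projective space $\PP(\bN^\chi)$. Let $h$ be the pullback of the hyperplane class. For a $\hT$-stable subspace $A\subseteq\bN^\chi$, let $I(A)\subseteq H^\bullet(Y_\chi)$ be the ideal of classes that vanish off the preimage of $\PP(A)$.

Give $\bN_\chi t^n\subseteq\bN[t^{\pm1}]$ the weight $\chi+n\hbar$. For a $\bT$-stable subspace $U\subseteq\bN[t^{\pm1}]$, let $U_\xi\subseteq\bN^\chi$ be the image of $U\cap\bigoplus_j\bN_{j\chi}t^{jn}$ under $t\mapsto1$. With $\bU=\bV\oplus t\bN[t]$, define
\[
m_\xi(w)=\min\bigl\{m\ge0: h^m I((w\bU)_\xi)\subseteq I(\bU_\xi)\bigr\},
\qquad
e_\xi(w)=\dim\frac{(w\bU)_\xi}{(w\bU)_\xi\cap\bU_\xi}.
\]

\begin{maintheorem}\label{thmA}
A class $\Gamma=\sum_wc_w[w]\in\HFl$ is polynomial if and only if
\begin{equation}\label{eq:crit}
\ord_\xi c_w\ge m_\xi(w)\qquad\text{for all }w\in\Wa\text{ and }\xi\in\Xi.
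\end{equation}
The polynomial classes form a subalgebra $\cA_{X,\bV}$. The subalgebra $\AFl$ is cut out by the conditions $\ord_\xi c_w\ge e_\xi(w)$, and $m_\xi(w)\le e_\xi(w)$. Hence $\AFl\subseteq\cA_{X,\bV}$, with equality exactly when $m_\xi(w)=e_\xi(w)$ for all $w$ and $\xi$.
\end{maintheorem}

In particular, $D_w=\prod_\xi\xi^{m_\xi(w)}$ is the least common denominator of the matrix coefficients \eqref{eq:poly} of $\bbS_w$, taken over all curve classes. For the subspaces $\bV$ that arise from stable envelopes, the exponents are dimensions.

\begin{maincor}\label{cor:dim}
Let $\bV$ be the nonpositive or the negative weight space of a dominant cocharacter $\tau$. Then either $e_\xi(w)=m_\xi(w)=0$, or
\[
e_\xi(w)=\dim\bN^{\ker\chi}\qquad\text{and}\qquad m_\xi(w)=\dim f(X^{\ker\chi}).
\]
Moreover, $\AFl=\cA_{X,\bV}$ if and only if $f(X^{\ker\chi})=\bN^\chi$ whenever $\bN^\chi\neq0$ and $\chi|_T\ne0$.
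\end{maincor}

The closest earlier result is \cite[Theorem~3]{CCL}, which shows that the Coulomb branch of \cite{BFN} is maximal when $X$ and the flavor symmetry are allowed to vary. Theorem~\ref{thmA} concerns a single $X$. The description of such algebras by conditions in codimension one goes back to \cite{KK,GKV,BFN}.

In the second part, $X$ is a conical symplectic resolution, $F=\Cx_k$ is the conical action, and $G$ preserves the symplectic form. The fixed locus $X^T$ is arbitrary. Consider the hyperplanes $\{\alpha=n\}\subseteq\lt_{\mathbb R}$, where $n\in\Z$ and $\alpha$ is a $T$-weight of the normal bundle of $X^T$. They divide $\lt_{\mathbb R}$ into open \emph{alcoves}. For $z\in\lt_\Q$, let $X_z$ be the fixed locus of $\exp(2\pi iz)$, which is again symplectic. If $z$ lies in the closure of an alcove $\nabla$, let
\[
\stab_{z,\nabla}\colon H^\bullet_\bT(X^T)\longrightarrow H^\bullet_\bT(X_z)
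\]
be the stable envelope \cite{MO} of $X_z$ for the chamber containing $z-\nabla$, with the equivariant parameter $a\in\lt$ replaced by $a+z\hbar$. Fix a generic dominant cocharacter $\tau$. Let $\nabla_0$ be the alcove containing its small positive multiples, and put $\stab^-=\stab_{0,\nabla_0}$.

For connected $C\subseteq X^T$, let $\beta_C\colon\lt_\Q\to H_2^G(X;\Q)$ be the linear map that sends a cocharacter to the class of a constant section, through $C$, of its Seidel space. Let $q^z$ act on the cohomology of each component $C$ of $X^T$ by $q^{\beta_C(z)}$. For $w=vt_\lambda$, let $\Phi_w$ move $X^T$ by $v$ and act on $\sP$ by $w$.

\begin{maintheorem}\label{thmB}
Let $X$ be any conical symplectic resolution and let $w\in\Wa$. Choose alcoves $\nabla_0,\nabla_1,\dots,\nabla_\ell=w\nabla_0$ and rational points $z_i\in\overline\nabla_{i-1}\cap\overline\nabla_i$. Let $R_i=\stab_{z_i,\nabla_{i-1}}^{-1}\stab_{z_i,\nabla_i}$, an $R$-matrix of $X_{z_i}$. Then
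\begin{equation}\label{eq:main}
\bbS_w\circ\stab^-=\stab^-\circ(q^{z_1}R_1q^{-z_1})\cdots(q^{z_\ell}R_\ell q^{-z_\ell})\,q^{w(0)}\,\Phi_w .
\end{equation}
\end{maintheorem}

The right-hand side contains no Gromov--Witten invariants, and it determines the action of all of $\HFl$. Together with Theorem~\ref{thmA}, it gives the following sharp form of \cite[Corollary~1]{CCCL}, in which power series are replaced by finite sums.

\begin{maincor}\label{cor:laurent}
Every $\Gamma\in\HFl$ acts by a Laurent polynomial in the Novikov variables. If $\bV$ is the nonpositive weight space of $\tau$, then $\Gamma$ preserves $\stab^-(H_\bT^\bullet(X^T))[q_G]$ if and only if $\Gamma\in\cA_{X,\bV}$.
\end{maincor}

For minuscule translations, only $R$-matrices of $X$ itself are needed, and \eqref{eq:main} is due to Maulik and Okounkov \cite[Chapter~8]{MO}. In the $K$-theory of quasimaps, factorizations of difference operators along affine walls, and the role of cyclic fixed loci in them, appear in the work of Kononov and Smirnov \cite{KS1,KS2,Ko,Sm}. It develops ideas of Okounkov and rests on limits of elliptic stable envelopes. That work suggested the shape of \eqref{eq:main}, but our proof does not use it.

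Both theorems come from one construction. For $x,y\in\lt_\Q$, counting sections of an $X$-bundle over an orbifold line gives an operator $S_{y,x}$ from the cohomology of $X_x$ to that of $X_y$. These operators compose, so a shift operator can be cut into arbitrarily short steps. Each pole is created at a single point of $\lt_\Q$, where its order is a topological quantity; this gives Theorem~\ref{thmA}. On a symplectic resolution, a short step is a stable envelope; this gives Theorem~\ref{thmB}. The use of lattices in $\bN[t^{\pm1}]$ indexed by fractional cocharacters is borrowed from \cite{We}. The $S_{y,x}$ are algebraic analogues of the Floer continuation maps between nonintegral slopes studied in \cite{RZ1,RZ2}.

\subsubsection*{Cotangent bundles of flag varieties}
In \S\ref{sec:flag} we derive the formula of \cite[Theorem~B]{CCCL}, up to signs, from \eqref{eq:main}. We also prove the following converse.

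\begin{maincor}\label{cor:flag}
Let $X=T^*(G/P)$, where $P$ contains no simple factor of $G$. Let $f$ be the moment map and $\bV=(\mathfrak b^-)^\perp$. Then $\cA_{X,\bV}$ is the trigonometric double affine Hecke algebra of $G$.
\end{maincor}

\subsubsection*{Namikawa--Weyl group action}
The Namikawa--Weyl group $\NW$ of $X$ acts on $H^\bullet_\bT(X)$ by Steinberg correspondences, and on $H_2^G(X;\Q)$ by monodromy. It does not preserve the effective cone, so the next statement makes sense only because of Corollary~\ref{cor:laurent}. Its counterpart for $T^*(G/P)$ is in \cite[\S3.4]{CCCL}.

\begin{maintheorem}\label{thmC}
For any conical symplectic resolution, the diagonal action of $\NW$ on $H^\bullet_\bT(X)_{\mathrm{loc}}[q_G]$ commutes with the action of $\HFl$. In particular, every class $\Gamma\cdot1$ is $\NW$-invariant.
\end{maintheorem}

\begin{exmp}\label{ex:hilb}
Let $X=\operatorname{Hilb}^d(\C^2)$ and $G=\operatorname{SL}_2$, with $\hT$ acting on $\C^2$ by the weights $\varepsilon_1=k+a$ and $\varepsilon_2=k-a$. Let $f\colon X\to\bN$ be arbitrary, and let $\bV$ be as in Corollary~\ref{cor:dim} with $a(\tau)>0$. The map $f$ factors through a finite map from $\operatorname{Sym}^d\C^2$. If $\chi$ is a multiple of neither $\varepsilon_i$, then $\ker\chi$ fixes only the cycle $d\cdot[0]$. If $\chi=b\varepsilon_i$, then it fixes the $\mu_b$-invariant cycles on the $i$-th axis. These form a family of dimension $\lfloor d/b\rfloor$ and lift to fixed subschemes. So for the reflection $s$, and for the cocharacter $\lambda$ with $a(\lambda)=1$,
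\[
D_s=\varepsilon_1^d,\qquad
D_{t_\lambda}=\prod_{\substack{1\le j\le b\le d\\ \gcd(j,b)=1}}(b\varepsilon_2-j\hbar)^{\lfloor d/b\rfloor}.
\]
Compare the exceptional parameter values in \cite{OP}.

Now let $d\ge3$. Taking $b=d$ shows that $\bN$ has a weight $j\varepsilon_1$ with $j\ge3$. As an $\operatorname{SL}_2$-module, it then also has the weight $j\varepsilon_1-2a$. This weight is positive on $\tau$ and not proportional to $\varepsilon_1$, so $e_\xi(s)>0$ for some $\xi\ne\varepsilon_1$. Hence the polynomial class $\varepsilon_1^d[s]$ lies outside $\AFl$ for \emph{every} choice of $\bN$ and $f$.
\end{exmp}

\begin{rem}
We do not treat shifts in the flavor directions. Nor do we treat the case where $\delta$ does not exist; there, weights of $\bN[t^{\pm1}]$ may be proportional to affine roots, and our separation of the coefficients $c_w$ does not apply.
\end{rem}

\subsection*{Notation}
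(Co)homology has rational coefficients, so we freely replace $\bT$ by a finite cover. Let $\sK$ be the fraction field of $\sP$, and write $M_{\mathrm{loc}}=M\otimes_\sP\sK$. The letter $\fp$ denotes a prime of $\sP$ of height one, and $M_\fp$ is the localization at $\fp$. If $\fp$ contains a weight of $\bN[t^{\pm1}]$, then $\fp=(\xi)$ for a unique $\xi\in\Xi$, and we write $\fp\in\Xi$.

Let $\Lambda$ be the cocharacter lattice of $T$, so that $\lt_\Q=\Lambda\otimes\Q$ and $\Wa=W\ltimes\Lambda$. An element $w=vt_\lambda$ acts on $\lt_\Q$ by $w(x)=v(x+\lambda)$, and on $\sP$ by $w(\chi+n\hbar)=v\chi+(n+\chi(\lambda))\hbar$. It acts on $\bT$-stable subspaces of $\bN[t^{\pm1}]$ through $\dot vt^\lambda$, where $\dot v\in N_G(T)$ lifts $v$.

Curve classes are taken modulo torsion, in $H_2^G(X;\Q)$, and their degrees are measured by a fixed equivariant ample line bundle. For a vector space $M$, let $M[[q_G]]$ consist of the sums $\sum m_\beta q^\beta$ with finitely many terms below any given degree. Let $M[q_G]$ consist of the finite sums. All operators are extended termwise.

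\section{Part I: Fractional shift operators and the exact range of polynomiality}

\subsection{Seidel orbifolds}
For $x\in\lt_\Q$, let $g_x=\exp(2\pi ix)$, let $r_x$ be its order, and let $X_x=X^{g_x}$. We let $(g,u)\in\bT$ act on $X_x$ by $gu^x$, and put $H_x=H_\bT^\bullet(X_x)$. Thus $H_0=H^\bullet_\bT(X)$. Since $\delta$ contracts $\bN$, the locus $X^{\hT}\subseteq f^{-1}(0)$ is compact, and $H_x$ is free over $\sP$ by the Bia{\l}ynicki-Birula decomposition. Put
\[
\bN(y,x)=\bigoplus_{\chi(x)\le n\le\chi(y)}\bN_\chi t^n,\qquad \bN(x)=\bN(x,x).
\]
Here and below, $n$ runs over integers. Setting $t=1$ identifies $\bN(x)$ with $\bN^{g_x}$, so $f$ restricts to a $\bT$-equivariant map $X_x\to\bN(x)$.

\begin{df}
Let $\cC$ be the line $\PP^1$, with coordinate $t$ and orbifold charts $t=s_0^{r_x}$ and $t^{-1}=s_\infty^{r_y}$. The \emph{Seidel orbifold} $\cE_{y,x}(X)\to\cC$ is obtained from $X\times\Cx$, with coordinates $(p,t)$, by attaching the charts $[(X\times\C)/\mu_{r_x}]$ and $[(X\times\C)/\mu_{r_y}]$, with coordinates $(p_0,s_0)$ and $(p_\infty,s_\infty)$, along
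\[
p=t^xp_0=t^yp_\infty .
\]
The cyclic groups rotate $s_0$ and $s_\infty$ and fix $p$. The torus $\bT$ acts by $(g,u)(p,t)=(gp,u^{-1}t)$.
\end{df}

This bundle is associated with a principal $T$-bundle, so it maps to $[X/G]$, and its curves have classes in $H_2^G(X;\Q)$. A constant section through $C\subseteq X^T$ has class $\beta_C(x-y)$.

Let $\cM^\beta_{y,x}$ be the stack of two-pointed twisted stable maps \cite{AV,AGV} of genus zero and class $\beta$ to $\cE_{y,x}(X)$, of degree one over $\PP^1$, whose markings lie over $0$ and $\infty$. An unmarked tree of rational curves carries no monodromy. So the domain $\Sigma$ is a copy of $\cC$ with trees attached, and the two markings have the same monodromies as $0,\infty\in\cC$. The corresponding components of the rigidified inertia stacks of the two fibers are $X_x$ and $X_y$. This gives $\bT$-equivariant maps
\[
\ev_0\colon\cM^\beta_{y,x}\to X_x,\qquad \ev_\infty\colon\cM^\beta_{y,x}\to X_y .
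\]
At an orbifold pole, the condition on the marking is open and closed. At an ordinary pole, we impose it on the virtual class by Gysin pullback. In all cases the virtual dimension is the Euler characteristic of the pullback to $\Sigma$ of the vertical tangent bundle.

\begin{lem}\label{lem:proper}
Composition with $f$ defines a proper $\bT$-equivariant map $\sect\colon\cM^\beta_{y,x}\to\bN(y,x)$. Its components in $\bN(x)$ and $\bN(y)$ are $f\circ\ev_0$ and $f\circ\ev_\infty$. Only finitely many $\beta$ occur below any given degree.
\end{lem}
\begin{proof}
The space of sections of the vector bundle $\cE_{y,x}(\bN)$ is $\bN(y,x)$. In each chart, $\Sigma\to\cC$ contracts trees of rational curves, so the derived pushforward of $\mathcal O_\Sigma$ is $\mathcal O_\cC$, also in families. Hence a stable map composed with $f$ factors through a section. This defines $\sect$ and identifies its components. The family
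\[
\cE_{y,x}(X)\times_{\cE_{y,x}(\bN)}\bigl(\cC\times\bN(y,x)\bigr)\longrightarrow\bN(y,x)
\]
is proper, with relatively projective coarse space. Twisted stable maps of bounded degree to its fibers form a stack that is proper over $\bN(y,x)$ \cite[Theorem~1.4.1]{AV}. The union of the $\cM^\beta_{y,x}$ of bounded degree is closed in this stack.
\end{proof}

As $\bN(y,x)^\bT=0$, the fixed locus of $\cM^\beta_{y,x}$ is proper. So the following pushforward is defined by localization.

\begin{df}
The \emph{fractional shift operator} $S_{y,x}\colon(H_x)_{\mathrm{loc}}[[q_G]]\to(H_y)_{\mathrm{loc}}[[q_G]]$ is the $\sK$-linear map
\[
S_{y,x}(\eta)=\sum_\beta q^\beta\,\ev_{\infty*}\bigl(\ev_0^*\eta\cap[\cM_{y,x}^\beta]^\vir\bigr).
\]
\end{df}

Let $w=vt_\lambda$. The map $\dot v\colon X_x\to X_{w(x)}$ induces a bijection $\Phi_w\colon H_x\to H_{w(x)}$ with $\Phi_w(c\eta)=w(c)\Phi_w(\eta)$ for $c\in\sP$. The map $(p,t)\mapsto(\dot vt^\lambda p,t)$ extends to an isomorphism $\cE_{y,x}(X)\simeq\cE_{w(y),w(x)}(X)$ over $[X/G]$, which acts on $p_0$ and $p_\infty$ by $\dot v$. Therefore
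\begin{equation}\label{eq:cov}
\Phi_wS_{y,x}=S_{w(y),w(x)}\Phi_w .
\end{equation}
The space $\cE_{0,\lambda}(X)$ is the usual Seidel space. In \cite[\S2.3]{CCCL}, $\bbS_{t_\lambda}$ is defined as $S_{0,\lambda}\Phi_{t_\lambda}$, and it is shown that $\bbS_w=\Phi_v\bbS_{t_\lambda}$. So
\begin{equation}\label{eq:Sw}
\bbS_w=S_{0,w(0)}\Phi_w .
\end{equation}

\subsection{Supports}
For a $\bT$-stable subspace $A\subseteq\bN(x)$, put
\[
U(x,A)=A\oplus\bigoplus_{n>\chi(x)}\bN_\chi t^n,\qquad
\cL(x,A)=\ker\bigl(H_x\to H_\bT^\bullet(X_x\setminus f^{-1}(A))\bigr).
\]
Equivalently, $\cL(x,A)$ is the image of the Borel--Moore homology of $X_x\cap f^{-1}(A)$. Write $\cL=\cL(0,\bV)$. Then $\bU=U(0,\bV)$, and for $w=vt_\lambda$ we have
\begin{equation}\label{eq:wU}
w\bU=U(w(0),\dot v\bV),\qquad\Phi_w\cL=\cL(w(0),\dot v\bV).
\end{equation}
The next lemma adapts the properness argument of \cite{CCL} and \cite[\S2.5]{CCCL}.

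\begin{lem}\label{lem:support}
Let $U=U(x,A)$ and $U'=U(y,A')$, and let $\epsilon\in\sP$ be the Euler class of $U/(U\cap U')$. Then
\[
\epsilon\,S_{y,x}\cL(x,A)\subseteq\cL(y,A')[[q_G]].
\]
\end{lem}
\begin{proof}
Let $\eta\in\cL(x,A)$. By Lemma~\ref{lem:proper}, $\ev_0^{-1}f^{-1}(A)=\sect^{-1}(U)$, so $\ev_0^*\eta\cap[\cM^\beta_{y,x}]^\vir$ is pushed forward from $\sect^{-1}(U)$. There, $\sect$ defines an equivariant section of the trivial bundle with fiber $U/(U\cap U')$. After multiplication by $\epsilon$, the class is therefore pushed forward from the zero locus $\sect^{-1}(U\cap U')$. Now $U'\cap\bN(y,x)\subseteq A'$, so $\sect=f\circ\ev_\infty$ on this locus. Hence $\ev_\infty$ is proper on it, with image in $f^{-1}(A')$. The pushforward defined by localization agrees with the proper pushforward, and the lemma follows.
\end{proof}

\subsection{Composition law}
For integral $x$ and $y$, the following localization argument is that of \cite{BMO,MO,Ir}.

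\begin{prop}\label{prop:comp}
We have $S_{x,x}=1$ and $S_{z,y}S_{y,x}=S_{z,x}$ for all $x,y,z\in\lt_\Q$.
\end{prop}
\begin{proof}
A $\bT$-fixed map consists of a constant section through a component $C$ of $X^{\hT}$, and possibly a tail over each pole which carries the marking. The tails over $0$ are the fixed points in the stacks $\mathcal K^{0,d}_x$ of two-pointed twisted stable maps of class $d\neq0$ to the fiber $[X/\mu_{r_x}]$. Their markings, denoted $0$ and $\bullet$, have the monodromy of $0\in\cC$ and its inverse. Define $\mathcal K_y^{\infty,d}$ in the same way. The tails are glued to the section by fiber products over $X_x$ and $X_y$ \cite[\S5]{AGV}. Let $\psi$ be the coarse cotangent class at $\bullet$, and put
\begin{align*}
M^0_x(\eta)&=\eta+\sum_dq^d\,\ev_{\bullet*}\Bigl(\frac{r_x\ev_0^*\eta}{-\hbar-\psi}\cap[\mathcal K_x^{0,d}]^\vir\Bigr),\\
M^\infty_y(\eta)&=\eta+\sum_dq^d\,\ev_{\infty*}\Bigl(\frac{r_y\ev_\bullet^*\eta}{\hbar-\psi}\cap[\mathcal K_y^{\infty,d}]^\vir\Bigr).
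\end{align*}
These operators depend only on $x$ and on $y$, respectively. They are invertible because each $d$ has positive degree.

Decompose the normal bundle of $C$ in $X$ into $\hT$-eigenbundles $\cN_\chi$. Normalize the domain at the two nodes. The inverse Euler class of the virtual normal bundle is then the product of those of the tails and of the following factors.
\begin{enumerate}
\item The section gives the inverse Euler class of $\sum_{n\ge\chi(x)}\cN_\chi t^n-\sum_{n>\chi(y)}\cN_\chi t^n$. Almost all terms cancel here.
\item A node over $0$ gives the Euler class of the normal bundle of $C$ in $X_x$, divided by the smoothing weight $(-\hbar-\psi)/r_x$.
\item A node over $\infty$ gives the Euler class of the normal bundle $\bigoplus_{n=\chi(y)}\cN_\chi t^n$ of $C$ in $X_y$, divided by $(\hbar-\psi)/r_y$.
\end{enumerate}
The horizontal direction contributes only $H^0(\cC,T_\cC)$. This cancels against the automorphisms of $(\cC,0,\infty)$ and the conditions on the markings. Virtual localization \cite{GP,CKL} now gives
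\[
S_{y,x}=M_y^\infty\,\Delta_{y,x}\,M_x^0,\qquad
(\Delta_{y,x}\eta)|_C=q^{\beta_C(x-y)}\prod_\chi\frac{\prod_{n\ge\chi(y)}e(\cN_\chi t^n)}{\prod_{n\ge\chi(x)}e(\cN_\chi t^n)}\;\eta|_C .
\]
Visibly $\Delta_{x,x}=1$ and $\Delta_{z,y}\Delta_{y,x}=\Delta_{z,x}$.

Use the coordinates $(gu^x,u)$ on $\bT$ to write $H_x=H^\bullet_{\hT}(X_x)[\hbar]$. In a basis of $H^\bullet_{\hT}(X_x)$, the coefficients of $M_x^0-1$ and $M_x^\infty-1$ are rational functions that vanish at $\hbar=\infty$. The same then holds for $S_{x,x}-1=M_x^\infty M_x^0-1$. By Lemma~\ref{lem:support} with $A=A'=\bN(x)$, the coefficients of $S_{x,x}-1$ are also polynomials, so they are zero. Thus $M_x^0=(M_x^\infty)^{-1}$, and the composition law for $S$ follows from that for $\Delta$.
\end{proof}

\begin{cor}\label{cor:local}
Suppose that $\fp\notin\Xi$, or that $\fp=(\xi)$ with $\xi\in\Xi$ and $U(x,A)_\xi=U(y,A')_\xi$. Then $S_{y,x}$ maps $\cL(x,A)_\fp[[q_G]]$ bijectively onto $\cL(y,A')_\fp[[q_G]]$.
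\end{cor}
\begin{proof}
Apply Lemma~\ref{lem:support} to $S_{y,x}$ and to its inverse $S_{x,y}$. Both Euler classes are units in $\sP_\fp$.
\end{proof}

\subsection{Orders of poles}
Put $\overline\cL=\bigcap_\fp\cL_\fp$, which lies in $H_0$ since $H_0$ is free. Let $\cL'\subseteq H_0$ be the module of classes $\gamma'$ allowed in \eqref{eq:poly}.

\begin{lem}\label{lem:dual}
A class $\gamma\in(H_0)_{\mathrm{loc}}$ satisfies $(\gamma,\cL')\subseteq\sP$ if and only if $\gamma\in\overline\cL$.
\end{lem}
\begin{proof}
Let $Z=f^{-1}(\bV)$. Since $f$ is proper and $\delta$ contracts $\bN$, we have $H_0=H^\bullet_\bT(f^{-1}(0))=H_\bT^\bullet(Z)$ and $H_\bT^\bullet(Z,Z\setminus f^{-1}(0))=H^\bullet_{\bT,c}(Z)$. So $\cL'$ is the image of $H^\bullet_{\bT,c}(Z)$, while $\cL$ is the image of $H^{\BM,\bT}_\bullet(Z)$. By the projection formula, the Poincar\'e pairing pulls back to the natural $\sP$-valued pairing of these two modules. As $\bigcap_\fp\sP_\fp=\sP$, this proves the ``if'' part.

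There is a universal coefficient spectral sequence $\Ext^i_\sP(H^\bullet_{\bT,c}(Z),\sP)\Rightarrow H^{\BM,\bT}_\bullet(Z)$ \cite{AFP}. Its terms with $i\ge2$ vanish at $\fp$. Hence $H^{\BM,\bT}_\bullet(Z)_\fp$ surjects onto $\Hom_\sP(H^\bullet_{\bT,c}(Z),\sP)_\fp$. So if $(\gamma,\cL')\subseteq\sP$, then some $\gamma_1\in\cL_\fp$ has the same pairings with $\cL'$ as $\gamma$. The module $\cL'$ contains all classes pushed forward from $X^{\hT}$, so it spans $(H_0)_{\mathrm{loc}}$. Therefore $\gamma=\gamma_1$.
\end{proof}

\begin{prop}\label{prop:matter}
Let $\xi=\chi+n\hbar\in\Xi$, $\fp=(\xi)$, $w\in\Wa$ and $c\in\sP_\fp$. The following are equivalent:
\[
\textup{(1)}\ \ c\,\bbS_w\cL\subseteq\cL_\fp[[q_G]];\qquad
\textup{(2)}\ \ c\,\bbS_w\overline\cL\subseteq\cL_\fp[[q_G]];\qquad
\textup{(3)}\ \ \ord_\xi c\ge m_\xi(w).
\]
\end{prop}
\begin{proof}
Write $w=vt_\lambda$, $A=(w\bU)_\xi$ and $A'=\bU_\xi$. By \eqref{eq:wU}, both $\Phi_w\cL$ and $\Phi_w\overline\cL$ span $\cL(w(0),\dot v\bV)_\fp$ over $\sP_\fp$. By \eqref{eq:Sw}, both (1) and (2) are therefore equivalent to
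\begin{equation}\label{eq:incl}
c\,S_{0,w(0)}\,\cL(w(0),\dot v\bV)_\fp[[q_G]]\subseteq\cL(0,\bV)_\fp[[q_G]].
\end{equation}
If $A=A'$, then \eqref{eq:incl} holds by Corollary~\ref{cor:local}, and $m_\xi(w)=0$. This covers the case where $\chi|_T=0$ and $n\ne0$. In all other cases we can choose $z\in\lt_\Q$ with $\chi(z)=n$. Then $\bN^\chi\subseteq\bN(z)$, and we have $U(z,A)_\xi=A$ and $U(z,A')_\xi=A'$. Factor $S_{0,w(0)}=S_{0,z}S_{z,w(0)}$ and apply Corollary~\ref{cor:local} to both factors. This turns \eqref{eq:incl} into
\begin{equation}\label{eq:classical}
c\,\cL(z,A)_\fp\subseteq\cL(z,A')_\fp .
\end{equation}

Write $\chi=b\chi_0$ with $\chi_0$ primitive and $b\ge1$. Since $\xi$ is primitive, $\chi_0(g_z)=e^{2\pi in/b}$ has order $b$. So $\ker\chi$ is generated by $g_z$ and its identity component. It follows that the fixed locus in $X_z$ of the subtorus $\ker\xi\subseteq\bT$ is $X^{\ker\chi}$. The torus $\bT$ acts on this locus through $\xi$. Consider the restriction maps
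\[
(H_z)_\fp\xrightarrow{\ \sim\ }H_\bT^\bullet(X^{\ker\chi})_\fp\longrightarrow
H_\bT^\bullet(X^{\ker\chi}\setminus f^{-1}(0))_\fp=H^\bullet(Y_\chi)\otimes_{\Q[\xi]}\sP_\fp,
\]
where $\xi$ acts on $H^\bullet(Y_\chi)$ by $\pm h$. The first map is bijective by the localization theorem. The second is surjective (Kirwan surjectivity). Indeed, $H^j(Y_\chi)$ is pure of weight $j$, while cohomology with supports of a smooth variety has weights at least $j+1$ in degree $j+1$.

Apply the localization theorem also to $X_z\setminus f^{-1}(A)$. It shows that $\cL(z,A)_\fp$ is the full preimage of $I(A)\otimes\sP_\fp$, and likewise for $A'$. Since $\sP_\fp$ is faithfully flat over $\Q[\xi]_{(\xi)}$, condition \eqref{eq:classical} says that $h^{\ord_\xi c}I(A)\subseteq I(A')$. This is (3).
\end{proof}

We use the following description of $\HFl_\fp$, which follows from the localization theorem (see \cite{KK}). Suppose that $\fp$ contains an affine root $\sa=\alpha+n\hbar$, where $\alpha$ is a root of $G$, and let $s=t_{n\alpha^\vee}s_\alpha$. The corresponding fixed locus in $\Fl_G$ is a disjoint union of lines joining $w$ to $sw$. So $\HFl_\fp$ is spanned by the classes $[w]$ and $\sa^{-1}([w]-[sw])$. If $\fp$ contains no affine root, then $\HFl_\fp$ is spanned by the $[w]$. The latter case includes all $\fp\in\Xi$, because $\xi(\delta)\neq0$ while affine roots vanish on $\delta$.

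\begin{prop}\label{prop:other}
If $\fp\notin\Xi$, then $\Gamma\cdot H_0\subseteq\cL_\fp[[q_G]]$ for every $\Gamma\in\HFl$.
\end{prop}
\begin{proof}
By Corollary~\ref{cor:local}, we have $\cL_\fp=(H_0)_\fp$, and each $S_{y,x}$ maps $(H_x)_\fp[[q_G]]$ onto $(H_y)_\fp[[q_G]]$. By \eqref{eq:Sw}, this settles the classes $[w]$.

Now let $\sa=\alpha+n\hbar\in\fp$, and choose $z\in\lt_\Q$ with $\alpha(z)=n$. Then $s(z)=z$, so \eqref{eq:cov} and Proposition~\ref{prop:comp} give
\[
\bbS_w-\bbS_{sw}=S_{0,z}\,(1-\Phi_s)\,S_{z,w(0)}\Phi_w .
\]
The connected group $G_\alpha$ generated by $T$ and the root subgroups of $\pm\alpha$ centralizes $g_z$, so it acts on $X_z$. Under $H_z=H^\bullet_{\hT}(X_z)[\hbar]$, the operator $\Phi_s$ becomes the usual action of $s_\alpha$, and $\sa$ becomes $\alpha$. As a $\sP$-module, $H_z$ is generated by the $s_\alpha$-invariant classes coming from $H^\bullet_{G_\alpha\times F}(X_z)$. Also, $s$ acts trivially on $\sP_\fp/(\sa)$. Hence $1-\Phi_s$ maps $(H_z)_\fp$ into $\sa(H_z)_\fp$. This settles the classes $\sa^{-1}([w]-[sw])$.
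\end{proof}

\subsection{Proof of Theorem~\ref{thmA}}
\begin{proof}[Proof of Theorem~\ref{thmA}]
By Lemma~\ref{lem:dual}, $\Gamma$ is polynomial if and only if $\Gamma\cdot\cL\subseteq\overline\cL[[q_G]]$. If \eqref{eq:crit} holds, then Propositions~\ref{prop:matter} and~\ref{prop:other} give the stronger inclusion $\Gamma\cdot\overline\cL\subseteq\overline\cL[[q_G]]$.

Conversely, let $\Gamma$ be polynomial and let $\fp=(\xi)\in\Xi$. Choose $\phi\in\lt_\Q^*$ such that the linear forms $w(\phi)$ are distinct for the finitely many $w$ with $c_w\ne0$. For $\gamma\in\cL$ and $j\ge0$,
\[
\sum_ww(\phi)^j\,c_w\bbS_w(\gamma)=\Gamma\cdot(\phi^j\gamma)\in\cL_\fp[[q_G]].
\]
The differences $w(\phi)-w'(\phi)$ are nonzero and vanish on $\delta$, so they are units in $\sP_\fp$. Inverting the Vandermonde matrix gives $c_w\bbS_w(\gamma)\in\cL_\fp[[q_G]]$ for each $w$. Proposition~\ref{prop:matter} now yields \eqref{eq:crit}. We have also shown that $\cA_{X,\bV}$ is the stabilizer of $\overline\cL[[q_G]]$, so it is a subalgebra.

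Let $\epsilon_w$ be the Euler class of $w\bU/(w\bU\cap\bU)$. It is a nonzero constant times $\prod_\xi\xi^{e_\xi(w)}$. Lemma~\ref{lem:support} gives $\epsilon_w\bbS_w\cL\subseteq\cL[[q_G]]$, so $m_\xi(w)\le e_\xi(w)$ by Proposition~\ref{prop:matter}.

By \cite[\S2.1]{CCCL}, $\AFl$ has a $\sP$-basis indexed by $\Wa$, whose $w$-th element is $\epsilon_w$ times the Schubert class of $w$, plus lower Schubert classes. Being free, $\AFl$ is the intersection of its localizations at the primes $\fp$. For $\fp\notin\Xi$, the localization is $\HFl_\fp$ by triangularity. The algebra also contains $\epsilon_w[w]$, the class of the fiber over $w$ of the variety of triples. For $\fp\in\Xi$, the class $[w]$ is a unit times the Schubert class of $w$, plus lower terms. So the $\epsilon_w[w]$ form a basis of $(\AFl)_\fp$. This proves the description of $\AFl$. The criterion for equality follows, because $D_w[w]\in\cA_{X,\bV}$.
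\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:dim}]
All weights of $\bN^\chi$ are positive multiples of $\chi$, so each of $\bU_\xi$ and $(w\bU)_\xi$ is $0$ or $\bN^\chi$. Both exponents vanish unless $\bU_\xi=0$ and $(w\bU)_\xi=\bN^\chi$. In that case $m_\xi(w)$ is the least $m$ with $h^m=0$. If $Y_\chi$ is empty, this is $0=\dim f(X^{\ker\chi})$. Otherwise $h$ is the pullback to a projective orbifold of an ample class on its image in $\PP(\bN^\chi)$. So $h^m\ne0$ exactly when $m$ is at most the dimension of that image, which is $\dim f(X^{\ker\chi})-1$.

If $\chi|_T=0$, then $e_\xi(w)=0$ for all $w$. If $\chi|_T\ne0$, then $e_{\chi-\hbar}(t_\lambda)=\dim\bN^\chi$ whenever $\chi(\lambda)<-1$. Since $f(X^{\ker\chi})$ is closed in $\bN^\chi$, the last assertion follows.
\end{proof}

\section{Part II: Case of conical symplectic resolutions and applications}
From now on, $X$ is symplectic and $X\to X^\aff=\operatorname{Spec}H^0(X,\mathcal O_X)$ is projective and birational. The group $F=\Cx_k$ contracts $X^\aff$ to a point and scales the symplectic form nontrivially, and $G$ preserves the form. We use the following standard facts.
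\begin{enumerate}
\item[(a)] Every subvariety of $X\times_{X^\aff}X$ is isotropic for the difference of the two symplectic forms \cite[\S2]{Ka}.
\item[(b)] The universal Poisson deformation $\sX\to\fc=H^2(X;\C)$ is smooth and topologically trivial. The action of $\hG$ extends to $\sX$, with $G$ acting fiberwise. The variety $\sX$ is projective over $\sX^\aff$, which is contracted by $F$ and has central fiber $X^\aff$. The map $\sX\to\sX^\aff$ is an isomorphism over the complement $\fc^\circ$ of finitely many linear hyperplanes.
\item[(c)] The group $\NW$ acts on $\sX^\aff$, covering a linear action on $\fc$ that preserves $\fc^\circ$. It commutes with $\hG$ and acts trivially on $X^\aff$.
\end{enumerate}
For (b) and (c), see \cite{Na1,Na2,Lo}, \cite[\S2]{BPW} and \cite[\S3.7]{MO}. We write $\sX(c)$ for the fiber over $c$. Because of the contraction, the components of $\sX^T$ and $\sX^{g_z}$ correspond bijectively to those of $X^T$ and $X_z$. Every component of $X_z$ meets $X^T$, so $X_x=X^T$ if $x$ lies in an alcove.

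\subsection{Stable envelopes as fractional shift operators}
Fix an alcove $\nabla$ and rational points $z\in\overline\nabla$ and $x\in\nabla$. Let $\nu\in\Lambda$ be a positive multiple of $z-x$. A normal weight $\alpha$ of $X^T$ in $X_z$ has $\alpha(z)\in\Z$ and $\alpha(x)\notin\Z$. So $\alpha(\nu)\ne0$, and the fixed locus of $\nu$ in $X_z$ is $X^T$.

For a component $C$ of $X^T$, let $\Attr(C)$ be the set of $p\in X_z$ with $\lim_{u\to0}\nu(u)p\in C$. Let $\cN_C^-$ be the $\nu$-negative half of the normal bundle of $C$ in $X_z$. Order the components by the transitive closure of the relation: $C'\le C$ if $C'$ meets $\overline{\Attr(C)}$. By \cite[Theorem~3.3.4]{MO}, the stable envelope is the unique $H^\bullet_{\hT}(\mathrm{pt})$-linear map such that, for $\eta\in H^\bullet_F(C)$:
\begin{enumerate}
\item[(i)] $\stab(\eta)$ is supported on $\bigcup_{C'\le C}\Attr(C')$;
\item[(ii)] $\stab(\eta)|_C=e(\cN_C^-)\,\eta$;
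\item[(iii)] for $C'<C$, the class $\stab(\eta)|_{C'}$ has degree less than $\operatorname{rk}\cN^-_{C'}$ as a polynomial on $\lt$.
\end{enumerate}
We always take the plus sign in (ii). Pulling back along $(g,u)\mapsto gu^z$ gives $\stab_{z,\nabla}$.

Choose an equivariant closed embedding of $\sX^\aff$ in a representation $\widetilde\bN$ with positive $F$-weights, and let $\tilde f\colon\sX\to\widetilde\bN$ be the induced map. Put
\[
Z(c)=\bigl\{(p,p')\in\sX(c)^{g_z}\times\sX(c)^T:\ \lim_{u\to0}\nu(u)\tilde f(p)=\tilde f(p')\bigr\},\qquad Z=Z(0).
\]
These sets are closed, and proper over the first factor. For $c\in\fc^\circ$, the set $Z(c)$ is smooth: it is the graph of the limit map on the attracting locus of a smooth affine variety. Fix a line in $\fc$ through $0$ that meets $\fc^\circ$. Let $\Theta$ be the specialization of $[Z(c)]$ along this line, and let $\Theta_C$ be its part in $X_z\times C$. The \emph{middle dimension} is half the dimension of the ambient component of $X_z\times X^T$.

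The next lemma is the construction of \cite[\S3.7]{MO}. We give the proof because the family $\sX^{g_z}$ need not be universal.

\begin{lem}\label{lem:special}
The variety $Z$ has at most the middle dimension, and the correspondence $\Theta$ induces $\stab_{z,\nabla}$.
\end{lem}
\begin{proof}
By properness of $\tilde f$, the variety $Z$ is the union of the pieces $Z_{C',C}=Z\cap(\Attr(C')\times C)$. Each piece is an affine bundle of rank $\operatorname{rk}\cN^-_{C'}$ over $C'\times_{X^\aff}C$. By (a), this base has dimension at most $\frac12(\dim C'+\dim C)$. This proves the first claim. In particular, a middle-dimensional Borel--Moore class on $Z$ is a combination of irreducible components, and it has a unique equivariant lift.

Let $\rho_{C'}\in H^{\BM,F}_\bullet(C'\times_{X^\aff}C)\otimes\Q[\lt]$ be the Gysin restriction of $\Theta_C$ to $C'\times C$. It has dimension $\frac12(\dim C'+\dim C)-\operatorname{rk}\cN^-_{C'}$. So its degree on $\lt$ is at most $\operatorname{rk}\cN^-_{C'}$. The part of exactly this degree has top-dimensional cycles as coefficients, so it can be computed after forgetting $F$. Specialization commutes with $T$-equivariant Gysin maps. Hence, after forgetting $F$, we have $\rho_{C'}=0$ for $C'\ne C$, and $\rho_C=e(\cN_C^-)\cap[\mathrm{diagonal}]$. This proves (iii).

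Let $C'$ be maximal such that $Z_{C',C}$ contains the generic point of a component of $\Theta_C$. Near $C'\times C$, the cycle $\Theta_C$ is the pullback to $Z_{C',C}$ of a nonzero top-dimensional cycle $\Omega$ on the base. So $\rho_{C'}=e(\cN^-_{C'})\cap\Omega$, whose part of degree $\operatorname{rk}\cN^-_{C'}$ is nonzero. By the previous paragraph, $C'=C$ and $\Omega$ is the diagonal. This proves (i) and (ii).
\end{proof}

\begin{prop}\label{prop:stab}
For rational points $z\in\overline\nabla$ and $x\in\nabla$, we have $S_{z,x}=\stab_{z,\nabla}\,q^{x-z}$. In particular, $S_{z,x}=q^{x-z}$ if $z\in\nabla$.
\end{prop}
\begin{proof}
Call the pair $(z,x)$ \emph{short} if, for every weight $\chi$ of $\widetilde\bN$, the closed interval with endpoints $\chi(z)$ and $\chi(x)$ contains no integer other than possibly $\chi(z)$. We first assume this. Then $\widetilde\bN(z,x)$ is the $\nu$-nonnegative part of $\widetilde\bN(z)$, and its component in $\widetilde\bN(x)$ is the $\nu$-invariant part. Lemma~\ref{lem:proper}, applied to $\tilde f$, shows that $(\ev_\infty,\ev_0)$ is a proper map $\cM^\beta_{z,x}\to Z$. The same holds for the family over our line. The coefficient of $q^\beta$ in $S_{z,x}$ is therefore induced by the correspondence
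\[
\Theta^\beta=(\ev_\infty,\ev_0)_*[\cM^\beta_{z,x}]^\vir\in H_\bullet^{\BM,\bT}(Z).
\]

The vertical tangent bundle is symplectic. So it has degree zero, and its age at each marking is half the codimension of the corresponding fixed component. Consider the part of the moduli space over $X'\times C$, where $X'$ is a component of $X_z$. By Riemann--Roch for twisted curves \cite[\S7]{AGV}, its virtual dimension is
\[
\dim X-\tfrac12\operatorname{codim}_XX'-\tfrac12\operatorname{codim}_XC=\tfrac12(\dim X'+\dim C).
\]
By Lemma~\ref{lem:special}, $\Theta^\beta$ is thus determined by its nonequivariant image. By deformation invariance of virtual classes \cite[\S7]{BF}, that image is the specialization of the analogous class for $\sX(c)$, where $c\in\fc^\circ$.

The fiber $\sX(c)$ is closed in $\widetilde\bN$, so its stable maps have no vertical components. They are the elements of $\widetilde\bN(z,x)$ with values in $\sX(c)$, namely the sections $t\mapsto t^zp$ with $p$ in the attracting locus of $\nu$ in $\sX(c)^{g_z}$. This holds over any base scheme, so $(\ev_\infty,\ev_0)$ identifies the union over $\beta$ of the moduli spaces with the smooth variety $Z(c)$. This variety has the expected dimension, so its virtual class is its fundamental class. A section whose limit lies in the deformation of $C$ degenerates under $\nu$ to a constant section, so it has class $\beta_C(x-z)$. Hence $\Theta^\beta$ is the sum of the $\Theta_C$ with $\beta_C(x-z)=\beta$. By Lemma~\ref{lem:special}, this proves the proposition for short pairs. If $z\in\nabla$, then $X_z=X^T$ and the stable envelope is the identity.

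In general, mark on the segment $[z,x]$ its endpoints and the finitely many points where a weight of $\widetilde\bN$ that is nonconstant on the segment takes an integer value. Insert the midpoint between any two consecutive marked points. A marked point and an adjacent midpoint form a short pair, and all points of the subdivision other than $z$ lie in $\nabla$. So $S_{y,y'}=q^{y'-y}$ for adjacent points $y,y'\ne z$, in either order. Composing these steps with the first one, by Proposition~\ref{prop:comp}, gives the result.
\end{proof}

\subsection{Proof of Theorem~\ref{thmB}}
\begin{proof}[Proof of Theorem~\ref{thmB}]
For an alcove $\nabla$, put $J_\nabla=S_{0,x}\,q^{-x}$ with $x\in\nabla$ rational. By Propositions~\ref{prop:comp} and~\ref{prop:stab}, this does not depend on $x$, and
\begin{equation}\label{eq:J}
S_{0,z}\,\stab_{z,\nabla}=J_\nabla\,q^z\qquad\text{for all rational }z\in\overline\nabla .
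\end{equation}
Taking $z=0$ gives $J_{\nabla_0}=\stab^-$. Taking $z=z_i$ for the two alcoves $\nabla_{i-1}$ and $\nabla_i$ gives
\[
J_{\nabla_{i-1}}^{-1}J_{\nabla_i}=q^{z_i}R_iq^{-z_i}.
\]
By uniqueness of stable envelopes, $\Phi_w\stab_{0,\nabla_0}=\stab_{w(0),w\nabla_0}\Phi_w$. So \eqref{eq:Sw} and \eqref{eq:J} give
\[
\bbS_w\stab^-=S_{0,w(0)}\stab_{w(0),w\nabla_0}\Phi_w=J_{\nabla_\ell}\,q^{w(0)}\Phi_w .
\]
Writing $J_{\nabla_\ell}=J_{\nabla_0}(J_{\nabla_0}^{-1}J_{\nabla_1})\cdots(J_{\nabla_{\ell-1}}^{-1}J_{\nabla_\ell})$ yields \eqref{eq:main}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:laurent}]
The maps $\stab^-$ and $R_i$ are invertible over $\sK$ and contain no Novikov variables. So \eqref{eq:main} gives the first claim.

The set $f^{-1}(\bV)$ is the union of the attracting sets $\Attr(C)$ for $-\tau$. By the proof of Lemma~\ref{lem:special}, for $\eta\in H_\bT^\bullet(C)$ the class $\stab^-(\eta)$ comes from a Borel--Moore class on $\bigcup_{C'\le C}\Attr(C')$, whose restriction to $\Attr(C)$ is the pullback of $\eta$. By induction on the order, these classes span $H^{\BM,\bT}_\bullet(f^{-1}(\bV))$. Hence $\cL$ is the image of $\stab^-$. This module is free, so $\overline\cL=\cL$. The second claim now follows from the first and Lemma~\ref{lem:dual}.
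\end{proof}

\subsection{Cotangent bundles of flag varieties}\label{sec:flag}
Let $X=T^*(G/P)$, with $F$ scaling the fibers with weight $k$. We identify $u\in W/W_P$ with the unit class of the corresponding fixed point. Put $\tilde w=q^{w(0)}\Phi_w$. The map $w\mapsto\tilde w$ is multiplicative, and $\tilde w(u)=q^{\beta_u(\lambda)}vu$ for $w=vt_\lambda$.

Let $s$ be a simple affine reflection, and let $z$ be a generic rational point of the corresponding facet of the fundamental alcove. Write the simple affine root as $\sa=\alpha+\alpha(z)\hbar$, where $\alpha>\alpha(z)$ on that alcove. The locus $X_z$ consists of a point for each $u=s_\alpha u$, and a copy of $T^*\PP^1$ for each pair $u\ne s_\alpha u$. On $T^*\PP^1$, the stable classes for $\nabla_0$ restrict to the two fixed points as $(\sa+k,k)$ and $(0,\sa)$. Those for $s\nabla_0$ restrict as $(-\sa,0)$ and $(k,k-\sa)$. So the $R$-matrix is $(k\Pi-\sa)/(k+\sa)$, where $\Pi$ exchanges the two points. Since $\tilde s(u)=q^z\Pi q^{-z}u$, formula \eqref{eq:main} reads
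\[
\bbS_s\stab^-(u)=\stab^-\Bigl(\frac{k\,u-\sa\,\tilde s(u)}{k+\sa}\Bigr)\qquad(u\ne s_\alpha u).
\]
If $u=s_\alpha u$, then $\tilde s(u)=u$ and $\bbS_s$ fixes $\stab^-(u)$. In both cases, the Demazure--Lusztig element $A_s=[s]+\frac k{\sa}([s]-1)$ sends $\stab^-(u)$ to $\pm\stab^-(\tilde s(u))$. An element $\pi$ of length zero preserves $\nabla_0$, so it acts through $\tilde\pi$. Multiplying these, we obtain
\[
A_{vt_\lambda}\cdot\stab^-(u)=\pm\,q^{\beta_u(\lambda)}\stab^-(vu).
\]
This is \cite[Theorem~B]{CCCL}, apart from the signs, which we do not track.

\begin{proof}[Proof of Corollary~\ref{cor:flag}]
The subspace $(\mathfrak b^-)^\perp$ is the negative weight space of a regular dominant cocharacter. The characters to be tested in Corollary~\ref{cor:dim} are $\chi=\alpha+k$ with $\alpha$ a root, and each $\bN^\chi$ is a line. The orbit $W\alpha$ spans the same space as the roots of a simple factor of $G$, so it does not consist of roots of the Levi subgroup of $P$. Hence some $T$-fixed cotangent fiber contains a line of weight $\chi$. The moment map is injective on that fiber, so $f(X^{\ker\chi})=\bN^\chi$. Thus $\cA_{X,\bV}=\AFl$. This is the trigonometric double affine Hecke algebra by \cite[\S3.1]{CCCL}.
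\end{proof}

\subsection{Namikawa--Weyl group action}
We recall the Springer-type construction of the action; compare \cite[\S3.4]{CG} and \cite[\S6]{BPW}. Let $\sigma\in\NW$. By (b) and (c), it defines $G$-equivariant isomorphisms $\sX(c)\to\sX(\sigma c)$ for $c\in\fc^\circ$. Through the identifications $H_2^G(\sX(c);\Q)=H_2^G(\sX;\Q)=H_2^G(X;\Q)$, it acts on curve classes.

For $z\in\lt_\Q$, take the closure of the graph of $\sigma$ on $\sX^{g_z}|_{\fc^\circ}$, and apply the Gysin map of $0\in\fc$. The result is a cycle on $X_z\times_{X^\aff}X_z$, of middle dimension in $X_z\times X_z$. By functoriality of Gysin maps, it is the specialization of the graph along any line through $0$ that meets $\fc^\circ$. Let $\sigma_z$ be the induced $\sP$-linear operator on $H_z$, and extend it by
\[
\sigma_z(q^\beta\eta)=q^{\sigma\beta}\sigma_z(\eta).
\]
The action in Theorem~\ref{thmC} is $\sigma\mapsto\sigma_0$. For $x$ in any alcove, $\sigma_x$ is one and the same operator on $H^\bullet_\bT(X^T)[q_G]$, which we call $\sigma_T$.

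\begin{proof}[Proof of Theorem~\ref{thmC}]
On generic fibers the maps $\sigma$ compose. Being $T$-equivariant, they also carry $Z(c)$ to $Z(\sigma c)$. Specialization commutes with convolution \cite[Theorem~2.7.23]{CG}, so Lemma~\ref{lem:special} gives
\[
(\sigma\sigma')_z=\sigma_z\sigma'_z,\qquad \sigma_z\,\stab_{z,\nabla}=\stab_{z,\nabla}\,\sigma_T .
\]
These are identities of middle-dimensional cycles on $X_z\times_{X^\aff}X_z$ and on $Z$. Neither variety has larger dimension, by (a) and Lemma~\ref{lem:special}, so the identities hold equivariantly. Hence $\sigma_T$ commutes with every $R_i$.

The operator $\sigma_T$ commutes with $\Phi_w$, because its cycle is $N_G(T)$-invariant. Suppose that this cycle has a component in $C'\times C$. Then $\sigma$ sends a point in the deformation of $C$ to a point in the deformation of $C'$, so $\sigma\circ\beta_C=\beta_{C'}$. Thus $\sigma_T$ commutes with every $q^z$. By \eqref{eq:main}, $\sigma_0$ commutes with every $\bbS_w$, and hence with $\HFl$.

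Finally, the graph of $\sigma$ projects isomorphically onto each factor. So $\sigma_0(1)=1$, and therefore $\Gamma\cdot1$ is invariant.
\end{proof}

\begin{thebibliography}{CCCL}
\bibitem[AGV]{AGV} D.~Abramovich, T.~Graber and A.~Vistoli, \emph{Gromov--Witten theory of Deligne--Mumford stacks}, Amer. J. Math. 130 (2008).
\bibitem[AV]{AV} D.~Abramovich and A.~Vistoli, \emph{Compactifying the space of stable maps}, J. Amer. Math. Soc. 15 (2002).
\bibitem[AFP]{AFP} C.~Allday, M.~Franz and V.~Puppe, \emph{Equivariant Poincar\'e--Alexander--Lefschetz duality and the Cohen--Macaulay property}, Algebr. Geom. Topol. 14 (2014).
\bibitem[BF]{BF} K.~Behrend and B.~Fantechi, \emph{The intrinsic normal cone}, Invent. Math. 128 (1997).
\bibitem[BPW]{BPW} T.~Braden, N.~Proudfoot and B.~Webster, \emph{Quantizations of conical symplectic resolutions I: local and global structure}, Ast\'erisque 384 (2016).
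\bibitem[BFN]{BFN} A.~Braverman, M.~Finkelberg and H.~Nakajima, \emph{Towards a mathematical definition of Coulomb branches of $3$-dimensional $\mathcal N=4$ gauge theories, II}, Adv. Theor. Math. Phys. 22 (2018).
\bibitem[BMO]{BMO} A.~Braverman, D.~Maulik and A.~Okounkov, \emph{Quantum cohomology of the Springer resolution}, Adv. Math. 227 (2011).
\bibitem[CCCL]{CCCL} K.~F.~Chan, K.~Chan, C.~H.~Chow and C.~H.~E.~Lam, \emph{Iwahori--Coulomb branches, stable envelopes, and quantum cohomology of cotangent bundles of flag varieties}, arXiv:2601.19691.
\bibitem[CCL]{CCL} K.~F.~Chan, K.~Chan and C.~H.~E.~Lam, \emph{Quantum cohomology, shift operators, and Coulomb branches}, arXiv:2505.23340.
\bibitem[CKL]{CKL} H.-L.~Chang, Y.-H.~Kiem and J.~Li, \emph{Torus localization and wall crossing for cosection localized virtual cycles}, Adv. Math. 308 (2017).
\bibitem[CG]{CG} N.~Chriss and V.~Ginzburg, \emph{Representation theory and complex geometry}, Birkh\"auser, 1997.
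\bibitem[GKV]{GKV} V.~Ginzburg, M.~Kapranov and E.~Vasserot, \emph{Residue construction of Hecke algebras}, Adv. Math. 128 (1997).
\bibitem[GP]{GP} T.~Graber and R.~Pandharipande, \emph{Localization of virtual classes}, Invent. Math. 135 (1999).
\bibitem[Ir]{Ir} H.~Iritani, \emph{Shift operators and toric mirror theorem}, Geom. Topol. 21 (2017).
\bibitem[Ka]{Ka} D.~Kaledin, \emph{Symplectic singularities from the Poisson point of view}, J. Reine Angew. Math. 600 (2006).
\bibitem[Ko]{Ko} I.~Kononov, \emph{Elliptic stable envelopes and 3d mirror symmetry}, thesis, arXiv:2106.09888.
\bibitem[KS1]{KS1} Y.~Kononov and A.~Smirnov, \emph{Pursuing quantum difference equations I: stable envelopes of subvarieties}, arXiv:2004.07862.
\bibitem[KS2]{KS2} Y.~Kononov and A.~Smirnov, \emph{Pursuing quantum difference equations II: 3D-mirror symmetry}, arXiv:2008.06309.
\bibitem[KK]{KK} B.~Kostant and S.~Kumar, \emph{The nil Hecke ring and cohomology of $G/P$ for a Kac--Moody group $G$}, Adv. Math. 62 (1986).
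\bibitem[Lo]{Lo} I.~Losev, \emph{Deformations of symplectic singularities and orbit method for semisimple Lie algebras}, Selecta Math. 28 (2022).
\bibitem[MO]{MO} D.~Maulik and A.~Okounkov, \emph{Quantum groups and quantum cohomology}, Ast\'erisque 408 (2019).
\bibitem[Na1]{Na1} Y.~Namikawa, \emph{Poisson deformations of affine symplectic varieties}, Duke Math. J. 156 (2011).
\bibitem[Na2]{Na2} Y.~Namikawa, \emph{Poisson deformations and birational geometry}, J. Math. Sci. Univ. Tokyo 22 (2015).
\bibitem[OP]{OP} A.~Okounkov and R.~Pandharipande, \emph{The quantum differential equation of the Hilbert scheme of points in the plane}, Transform. Groups 15 (2010).
\bibitem[RZ1]{RZ1} A.~F.~Ritter and F.~\v{Z}ivanovi\'c, \emph{Filtrations on quantum cohomology from the Floer theory of $\C^*$-actions}, arXiv:2304.13026.
\bibitem[RZ2]{RZ2} A.~F.~Ritter and F.~\v{Z}ivanovi\'c, \emph{Filtrations on equivariant quantum cohomology and Hilbert--Poincar\'e series}, arXiv:2410.17237.
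\bibitem[Se]{Se} P.~Seidel, \emph{$\pi_1$ of symplectic automorphism groups and invertibles in quantum homology rings}, Geom. Funct. Anal. 7 (1997).
\bibitem[Sm]{Sm} A.~Smirnov, \emph{Enumerative geometry via elliptic stable envelope}, arXiv:2408.05643.
\bibitem[We]{We} B.~Webster, \emph{Koszul duality between Higgs and Coulomb categories $\mathcal O$}, arXiv:1611.06541.
\end{thebibliography}
\end{document}
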